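# Classification of outer group actions on stably finite simple nuclear C*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify amenable, pointwise outer actions of countable groups on stably finite, separable, simple, nuclear, $\mathcal Z$-stable C*-algebras. The algebras need not be unital or satisfy the UCT, and the actions need not be strongly outer. Such an action is determined by its extension to the tracial completion and one morphism in equivariant KK-theory. For unital algebras and equivariantly $\mathcal Z$-stable actions, we replace the extension by an explicit invariant made of twisted traces. As an application, outer actions of torsion-free amenable groups on the Jiang–Su algebra are classified by Ocneanu's invariants.

## 1. Introduction

Call a C*-algebra *admissible* if it is separable, simple, nuclear and $\mathcal Z$-stable, and has a nonzero densely defined lower semicontinuous trace. Throughout, $G$ is a countable discrete group with identity $e$. An action $\alpha$ is *outer* if no $\alpha_g$ with $g\ne e$ is implemented by a unitary multiplier. It is *strongly outer* if each such $\alpha_g$ remains outer in the weak closure for every $\alpha_g$-invariant trace.

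### Previous results

Unital admissible algebras satisfying the UCT are classified by K-theory and traces. This is the theorem of Elliott, Gong, Lin and Niu [EGLN], together with [GLN, TWW, CETWW]; see also [CGSTW]. The non-unital UCT case is due to Gong and Lin [GL]. Without the UCT, Schafhauser [S2] proved that two unital admissible algebras are isomorphic if some unital embedding between them is invertible in KK and on traces.

On the purely infinite side, Gabe and Szabó [GS2] classified all amenable outer actions of all countable groups by $KK^G$. The best stably finite result is the recent paper [SO]. It classifies amenable, *strongly outer* actions of groups with the *Haagerup property* on *unital* algebras. I claim no novelty in that range, and I have not compared its invariant or its proofs with those below.

Strong outerness is a substantial restriction. For irrational $t$, the automorphism $\bigotimes_n \operatorname{Ad}\operatorname{diag}(e^{2\pi it},1,\dots,1)$ of $\bigotimes_n M_{2^n}$ generates an outer action of $\mathbb Z$ that is inner in the weak closure. Moreover, the characteristic invariants of Connes, Jones and Ocneanu [Oc] vanish for strongly outer actions. Beyond strong outerness I know only special cases, such as Nawata's work on finite abelian groups and the Razak–Jacelon algebra $\mathcal W$ [Na].

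### The general theorem

Let $A$ be admissible. Fix a nonzero positive $a_0$ in its Pedersen ideal, with $a_0=1$ if $A$ is unital. Let $\Delta$ be the compact set of traces with $\tau(a_0)=1$. Put
$$\|x\|_2=\sup_{\tau\in\Delta}\tau(x^*x)^{1/2},\qquad 
\|x\|_T=\inf_{x=y+z}\big(\|y\|+\|z\|_2\big)=\inf_{t\ge0}\big(t+\|(|x|-t)_+\|_2\big).$$
The *tracial completion* $\bar A$ is the C*-algebra of bounded $\|\cdot\|_T$-Cauchy sequences modulo null sequences. It does not depend on $a_0$. For unital $A$ we have $\|\cdot\|_T=\|\cdot\|_2$, and $\bar A$ is the usual uniform tracial completion. If $\Delta=\{\tau\}$, it is the ideal of $\tau$-compact operators in $\pi_\tau(A)''$.

Actions extend to $\bar A$. A *tracial conjugacy* is a cocycle conjugacy $\bar A\to\bar B$ that is a $\|\cdot\|_T$-homeomorphism of unit balls. Write $i_B:B\to\bar B$ for the inclusion. For nonseparable $C$, $KK^G(A,C)$ means the inductive limit over separable invariant subalgebras of $C$.

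**Theorem A.** *Let $\alpha,\beta$ be amenable outer actions of $G$ on admissible algebras $A,B$, both unital or both non-unital. They are cocycle conjugate if and only if there are a tracial conjugacy $\Theta$ and an invertible $\kappa\in KK^G(A,B)$ such that*
$$(i_B)_*\kappa=[\Theta|_A]\quad\text{in }KK^G(A,\bar B)\tag{1}$$
*and, in the unital case, $\kappa_*[1_A]=[1_B]$ in $K_0(B)$.*

This is the stably finite counterpart of the Gabe–Szabó classification, for the same discrete groups and actions. For trivial $G$ it gives a classification without the UCT that includes stably projectionless algebras. If in addition $A,B$ are unital and monotracial and satisfy the UCT, then $KK(A,\bar B)=\operatorname{Hom}(K_0(A),\mathbb R)$, and (1) is Elliott's pairing condition.

### An explicit invariant

Let $A$ be unital, and let $\hat A$ be the finite part of $A^{**}$, with centre-valued trace $\operatorname{tr}$. Let $u_g$ be the canonical unitaries of the crossed product, and put
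$$Z_g=\{w\in\hat Au_g: wa=aw\text{ for all }a\in\hat A\}.$$
Let $z_g$ be the largest central projection on which $\alpha_g$ is inner. Then $Z_g=Z_ew_g$ for some $w_g$ with $w_g^*w_g=w_gw_g^*=z_g$. Define
$$E:\hat Au_g\to Z_g,\qquad E(y)=\operatorname{tr}(yw_g^*)w_g .$$
The *twisted trace invariant* $\mathsf T(\alpha)$ consists of:

- the spaces $Z_g$, with their products and adjoints;
- the action $\operatorname{Ad}u_k:Z_g\to Z_{kgk^{-1}}$;
- the norm closures of the subspaces $E(Au_g)\subset Z_g$.

The predual of $Z_g$ is the space of $\alpha_g$-twisted traces, and the third item records its weak* topology. For a strongly outer action, $\mathsf T(\alpha)$ amounts to the $G$-simplex $T(A)$. For a monotracial algebra it is Ocneanu's normal subgroup and characteristic invariant. In general it is a topological refinement of the Sutherland–Takesaki invariant [ST].

An action is *equivariantly $\mathcal Z$-stable* if it is cocycle conjugate to its tensor product with $\mathrm{id}_{\mathcal Z}$. For amenable $G$ and unital admissible algebras this is automatic [OAI]; see also [Gar].

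**Theorem B.** *Let $\alpha,\beta$ be amenable, outer, equivariantly $\mathcal Z$-stable actions of $G$ on unital admissible algebras $A,B$.*

1. *For every isomorphism $\gamma:\mathsf T(\alpha)\to\mathsf T(\beta)$ there is a tracial conjugacy $\Theta$ with $E\Theta=\gamma E$. The class $[\gamma]:=[\Theta|_A]\in KK^G(A,\bar B)$ depends only on $\gamma$.*
2. *The actions are cocycle conjugate if and only if there are such a $\gamma$ and an invertible $\kappa\in KK^G(A,B)$ with $\kappa_*[1_A]=[1_B]$ and $(i_B)_*\kappa=[\gamma]$.*

**Corollary C.** *Let $G$ be torsion-free and amenable, and let $A$ be $\mathcal Z$, a UHF algebra of infinite type, $\mathcal W$, or $\mathcal W\otimes\mathcal K$. Two outer actions of $G$ on $A$ are cocycle conjugate if and only if their extensions to $\pi_\tau(A)''$ are. The same holds for $G=\mathbb Z$ and every UHF algebra.*

By [Oc], the actions in Corollary C are therefore classified by the weakly inner subgroup, the characteristic invariant and, for $\mathcal W\otimes\mathcal K$, the module.

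I do not determine the range of the invariant. Nor do I decide whether, for trivial $G$ and without the UCT, (1) follows from the pairing with $K_0$ alone (compare the conjecture in [S2]).

### Method

We use Schafhauser's approach through the trace-kernel extension [S1, CGSTW]. Section 3 classifies equivariant lifts through that extension. Section 4 uses a homotopy witnessing (1) to select a lift that is invariant under reindexing. Sections 5 and 6 treat twisted traces, using a Gaussian Rokhlin lemma and an Eilenberg swindle.

## 2. Preliminaries

### Bundles

We encode cocycles by Fell bundles over $G$, called simply *bundles*. A $G$-algebra $C$ gives the bundle $\mathcal C=(Cv_g)_{g\in G}$ inside $C\rtimes_rG$. For $\mathcal A$ we write $u_g$ in place of $v_g$. Elements of bundles are always homogeneous.

A *morphism* is a family of linear maps between corresponding fibres that preserves products and adjoints. The isomorphisms $\mathcal A\to\mathcal B$ are exactly the cocycle conjugacies $au_g\mapsto\varphi(a)c_gv_g$. Unitary equivalence always uses unitaries in the unitization of the fibre over $e$.

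We use amenability of $\alpha$ in the equivalent form of Exel's approximation property [OS]: there are finitely supported $\zeta_n:G\to A$ with
$$\sum_h\zeta_n(h)^*\zeta_n(h)\le1,\qquad \sum_h\zeta_n(gh)^*y\,\zeta_n(h)\to y\quad(y\in\mathcal A_g).\tag{2}$$

### Sequence algebras

Put $B_\infty=\ell^\infty(B)/c_0(B)$, with constant embedding $\iota_B$. Let $J_B$ be the ideal of $\|\cdot\|_T$-null sequences, and let
$$q:B_\infty\to N_B=B_\infty/J_B\supset\bar B$$
be the quotient map. On $N_B$ use the norm $\limsup\|x_n\|_T$.

A *-homomorphism between admissible algebras is $\|\cdot\|_T$-bounded, because it pulls $\Delta$ back to a bounded set of traces. A bounded sequence $y_n$ in a fibre is tracially null exactly when $y_ny_n^*$ is. So tracial continuity of a morphism on bounded sets can be checked in degree $e$.

By *saturation* we mean the usual diagonal argument (Kirchberg's $\varepsilon$-test). Consider countably many equations in countably many bounded variables of $\mathcal B_\infty$, each required either exactly or modulo $J_B$. If every finite subsystem is approximately solvable, then the whole system is solvable.

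A map $r:\mathbb N\to\mathbb N$ with $r(n)\to\infty$ induces a reindexing $r^*$ of $\mathcal B_\infty$ and $\mathcal N_B$. It fixes $\iota_B(\mathcal B)$ and $\bar{\mathcal B}$. The next lemma is standard; compare [Gab, Theorem 4.3].

**Lemma 2.1.** *If $\Phi:\mathcal A\to\mathcal B_\infty$ is unitarily equivalent to every $r^*\Phi$, then it is unitarily equivalent to $\iota_B\varphi$ for a morphism $\varphi:\mathcal A\to\mathcal B$.*

*Proof.* Represent $\Phi$ by maps $\Phi_n$. Given a finite set and $\varepsilon>0$, the maps $\Phi_n,\Phi_m$ are conjugate within $\varepsilon$ on that set for all large $n$ and all $m\ge n$. Otherwise, choosing a bad partner $r(n)\ge n$ for infinitely many $n$ contradicts the hypothesis. Hence suitable conjugates of a subsequence converge on a countable dense sub-bundle. The limit extends to a morphism $\varphi$, and the $\Phi_n$ are asymptotically conjugate to $\varphi$. ∎

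For unital $B$, the same proof works in $\|\cdot\|_2$, with $\mathcal N_B,\bar{\mathcal B}$ in place of $\mathcal B_\infty,\mathcal B$ and equivalences implemented by sequences of unitaries. Elliott's two-sided intertwining argument also applies verbatim to bundles, in either norm.

### KK-theory

For a bundle $\mathcal C$, let $\mathcal C^\sharp$ be the C*-completion of the finitely supported $G\times G$ matrices with $(g,h)$ entry in $\mathcal C_{g^{-1}h}$. The group acts by translating indices. This functor is exact and preserves homotopies. For the bundle of a $G$-algebra $C$ it gives $C\otimes\mathcal K(\ell^2G)$ with the diagonal action. Put
$$\mathsf K_A(\mathcal C)=KK^G(A,\mathcal C^\sharp),$$
which equals $KK^G(A,C)$ in that case.

A morphism $\Phi:\mathcal A\to\mathcal C$ has class $[\Phi]=\Phi_*(1)$. If $\Phi,\Psi:\mathcal C\to\mathcal D$ agree modulo an ideal $\mathcal J$, split exactness gives a natural difference map $(\Phi,\Psi)_*:\mathsf K_A(\mathcal C)\to\mathsf K_A(\mathcal J)$. For $\mathcal C=\mathcal A$ write $[\Phi,\Psi]=(\Phi,\Psi)_*(1)$.

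**Lemma 2.2.** *If $A$ is separable and nuclear and $\alpha$ is amenable, then $\mathsf K_A$ has six-term exact sequences for all extensions of bundles.*

*Proof.* We follow the idea of [KS, Appendix]. It suffices to show that $KK^G(A,\cdot)$ is half-exact on separable $G$-algebras.

Let $D\to C$ be an equivariant surjection with $C\rtimes_rG$ nuclear. The Choi–Effros theorem gives a completely positive contractive section $s:C\rtimes_rG\to D\rtimes_rG$. With $P:D\rtimes_rG\to D$ the canonical expectation,
$$c\otimes e_{g,h}\longmapsto P\big(v_g\,s(v_g^*cv_h)\,v_h^*\big)\otimes e_{g,h}$$
is an equivariant completely positive contractive section of $D\otimes\mathcal K(\ell^2G)\to C\otimes\mathcal K(\ell^2G)$.

An element of $E^G(A,B)$ is represented by an equivariant asymptotic morphism between the suspended stabilizations $A',B'$ [GHT]. Its pullback extension $0\to SB'\to D\to A'\to0$ has a KK-class by the preceding paragraph, since $A'\rtimes_rG$ is nuclear. This defines a map $\mu:E^G(A,B)\to KK^G(A,B)$, natural for equivariant homomorphisms in $B$. With the appropriate sign, it sends $1$ to $1$.

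Every $KK^G$-class is a composite of homomorphisms and inverses of KK-invertible homomorphisms [Me]. So $\mu$ is left inverse to the canonical map $KK^G(A,\cdot)\to E^G(A,\cdot)$. Since $E^G(A,\cdot)$ is half-exact [GHT, Theorem 6.20], so is its retract. ∎

A *representation over* a separable $G$-algebra $C$ is a morphism from $\mathcal A$ to the bundle of $M(C\otimes\mathcal K)$, with trivial action on $\mathcal K$. Two representations form a *pair* if they agree modulo $C\otimes\mathcal K$.

**Lemma 2.3.** *Every element of $KK^G(A,C)$ is the class of a pair. If a pair $(\Phi,\Psi)$ has class zero, there are a representation $\sigma$ and a continuous path of unitaries $W_t\in1+C\otimes\mathcal K$ with $W_0=1$ and $\operatorname{Ad}W_t\circ(\Phi\oplus\sigma)\to\Psi\oplus\sigma$ pointwise.*

*Proof.* By Thomsen [Th], every class is given by a Cuntz pair of cocycle representations. Such a Cuntz pair is a pair in our sense.

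The stable uniqueness theorem of Gabe and Szabó [GS1, main theorem] gives the second assertion for anchored Cuntz pairs of cocycle representations, with convergence of both the maps and the cocycles. Pairs with both cocycles trivial are anchored. Apply it to the equivariant pair $(\Phi^\sharp,\Psi^\sharp)$.

The bundle of the $G$-algebra $\mathcal A^\sharp$ contains $\mathcal A$ naturally as its $(e,e)$ corner. Restrict to this corner, and remove the inner action on the factor $\mathcal K(\ell^2G)$ of $\mathcal C^\sharp$ by a bundle isomorphism. The pair becomes $(\Phi\oplus0,\Psi\oplus0)$. Include the zero summand in $\sigma$. ∎

## 3. Classification of lifts

In this section $A$ is admissible and **non-unital**, and $\alpha$ is amenable and outer. We extend representations and states to $\mathcal A\cup\{1\}$ by $1\mapsto1$. The use of excision follows Kirchberg and Matui–Sato [MS].

**Lemma 3.1.** *There are a state $\omega$ on $A\rtimes_rG$, vanishing on $\mathcal A_g$ for $g\ne e$, and norm-one positive $h_n\in A$ such that $\|h_n(y-\omega(y))h_n\|\to0$ for all $y\in\mathcal A$.*

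*Proof.* Let $(y_n)$ enumerate a countable dense subset of $\mathcal A$, each element infinitely often. In any nonzero hereditary subalgebra $H\subset A$ there is a norm-one positive $h$ with $\|h(y_n-t_n)h\|<1/n$ for some scalar $t_n$. In degree $e$ this is excision of a pure state. In other degrees it holds with $t_n=0$, by outerness and Kishimoto's lemma [Ki, Lemma 1.1].

After a small change by functional calculus, $h$ acts as a unit on a smaller nonzero hereditary subalgebra. Inductively we obtain such elements $h_n$ with $h_nh_m=h_m$ for $m>n$. By compactness some state $\omega$ has $\omega(h_n)=1$ for all $n$. Then $|\omega(y_n)-t_n|<1/n$, and the assertions follow. ∎

**Lemma 3.2.** *Let $\sigma$ be a representation over $C$ and let $\xi\in C\otimes\mathcal K$. On $\mathcal A\cup\{1\}$, the map $y\mapsto\xi^*\sigma(y)\xi$ is a pointwise norm limit of maps*
$$y\mapsto\sum_{i,j}c_i^*\,\omega(d_i^*yd_j)\,c_j,\tag{3}$$
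*where $d_i\in\mathcal A$ and $c_i\in\mathcal C\otimes\mathcal K$ have mutually inverse degrees.*

*Proof.* First consider only $y\in\mathcal A$. Take $\zeta$ as in (2), supported on a finite set $F$, and write $\zeta(h)=n_hm_h^*$ with $n_h,m_h\in\mathcal A_h$. The elements $\eta_h=\sigma(m_h)^*\xi v_h$ have degree $e$. The map
$$\rho:A\to M_F(C\otimes\mathcal K),\qquad\rho(a)=[\eta_g^*\sigma(a)\eta_h]_{g,h},$$
is completely positive, so by nuclearity it approximately factors through a matrix algebra.

The GNS representation of $\omega|_A$ is faithful and its unitization contains no nonzero compact operator. By Glimm's lemma, the first factor can be taken to be $a\mapsto[\omega(d_i^*ad_j)]$ with $d_i\in A$. Factor the Choi matrix of the second factor, using stability of $C\otimes\mathcal K$. On any prescribed finite set this gives
$$\rho(a)_{g,h}\approx\sum_{i,j}c_{ig}^*\,\omega(d_i^*ad_j)\,c_{jh}.$$
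Now use the families $n_gd_i$ and $c_{ig}v_g^*$ in (3). For $y$ of degree $k$, only the terms with $g=kh$ survive. Their sum is close to
$$\sum_hv_{kh}\,\rho(n_{kh}^*yn_h)_{kh,h}\,v_h^*=\xi^*\sigma\Big(\sum_h\zeta(kh)^*y\zeta(h)\Big)\xi\approx\xi^*\sigma(y)\xi .$$

To include $y=1$, take $f$ far out in an approximate unit of $A$. Replacing each $d_i$ in (3) by $fd_i$, we approximate $y\mapsto\xi^*\sigma(fyf)\xi$ on $\mathcal A\cup\{1\}$. By Glimm's lemma, the character $\chi$ with $\chi(1)=1$ and $\chi|_{\mathcal A}=0$ is a limit of functionals $\omega(d^*\cdot d)$ with $d\in A$. So we can also approximate $y\mapsto\chi(y)\,\xi^*(1-\sigma(f^2))\xi$. Finally, the maps (3) are closed under sums: multiply the $c_i$ by isometries of $M(\mathcal K)$ with orthogonal ranges. ∎

Let $(\pi,H,\Omega)$ be the GNS triple of $\omega$. Over any $C$, define the *scalar representation* $\sigma_0(y)=\pi(y)v_g$, for $y\in\mathcal A_g$, on $H\otimes\ell^2\otimes C$. It is compatible with surjections of coefficient algebras.

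**Lemma 3.3.** *If a pair $(\Phi,\Psi)$ over $C$ has class zero, then $\Phi\oplus\sigma_0$ and $\Psi\oplus\sigma_0$ are approximately conjugate by unitaries in the identity component of $U(1+C\otimes\mathcal K)$.*

*Proof.* Take $\sigma$ and $W_t=1+k_t$ from Lemma 2.3. The isometry $R:\eta\mapsto\Omega\otimes\eta$ satisfies $R^*\sigma_0(y)R=\omega(y)$. Apply Lemma 3.2 with $\xi$ running through an approximate unit. We obtain a bounded sequence $T_n=\sum_i\sigma_0(d_i)Rc_i$ of degree $e$ with $T_n^*\sigma_0(y)T_n\to\sigma(y)$ strictly, for $y\in\mathcal A\cup\{1\}$. Expanding the square shows that $(\sigma_0(y)T_n-T_n\sigma(y))k\to0$ for compact $k$.

Hence the maps $\Lambda_n(k)=(1\oplus T_n)k(1\oplus T_n)^*$ are asymptotically multiplicative. They carry the compact element $W_t(\Phi\oplus\sigma)(y)-(\Psi\oplus\sigma)(y)W_t$ asymptotically to the corresponding expression for $1+\Lambda_n(k_t)$ and $\sigma_0$. Choose $t$ large, then $n$ large, and take polar parts of $1+\Lambda_n(k_s)$ for $0\le s\le t$. ∎

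Now let $B$ be an admissible $G$-algebra. Let $\Theta:\mathcal A\to\bar{\mathcal B}$ be a morphism with $\Theta(A)$ tracially dense in $\bar B$. It is injective, since $A$ is simple. Put $J=J_B$ and $\mathcal E=q^{-1}(\Theta(\mathcal A))\subset\mathcal B_\infty$. For $y\in\mathcal E$ write $\dot y=\Theta^{-1}q(y)$, and put $\dot1=1$.

**Lemma 3.4.** *For a separable sub-bundle $\mathcal S\subset\mathcal E$ and a positive contraction $f\in J$, there are $r_1,r_2,\ldots\in J$ with*
$$r_k^*yr_l=\delta_{kl}\,\omega(\dot y)f\qquad(y\in\mathcal S\cup\{1\}).$$

*Proof.* It suffices to find one element $r$. Indeed, when choosing $r_l$, we can add to $\mathcal S$ the elements $y^*r_kr_k^*y\in J$ for $k<l$; this forces $r_k^*yr_l=0$. By saturation it suffices to work within $\varepsilon$ on a finite set of elements $y$.

*A rank estimate.* If $(b_n)$ is a positive lift of $\Theta(a)$, with $0\ne a\in A_+$, then
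$$\liminf_n\inf_{\tau\in\Delta}d_\tau(b_n)>0.\tag{4}$$
To see this, fix a norm-one $b\in B_+$ and put $c_0=\inf_\Delta d_\tau((b-\frac12)_+)>0$. By simplicity and density, $\|b-\Theta(\sum_{i\le m}a_iaa_i')\|_T<\delta$ for suitable $a_i,a_i'\in A$. Subadditivity of singular value distributions gives
$$c_0\le m\,d_\tau(b_n)+\delta^2/(\tfrac12-\delta)^2$$
for large $n$ and all $\tau\in\Delta$. Taking $\delta$ small proves (4).

*Construction of $r$.* Choose $h$ from Lemma 3.1 with $\|h(\dot y-\omega(\dot y))h\|<\varepsilon$ on the finite set, and lift $\Theta(h)$ to a positive contraction $k$. For $f'$ far out in an approximate unit of $J$, the element $c=k(1-f')$ satisfies $\|c^*(y-\omega(\dot y))c\|<\varepsilon$.

The sequence $b_n=(c_n^*c_n-\frac12)_+$ satisfies (4), whereas $d_\tau((f_n-\varepsilon/2)_+)\to0$ uniformly on $\Delta$. By strict comparison [Rø], for large $n$ there is $w_n$ with $w_n^*w_n=(f_n-\varepsilon)_+$ and $w_nw_n^*\in\overline{b_nBb_n}$. Put
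$$r=c\,\max(c^*c,\tfrac12)^{-1/2}\,w.$$
Then $r^*r=(f-\varepsilon)_+$ and $\|r^*(y-\omega(\dot y))r\|\le2\varepsilon$. ∎

Let $D\subset B_\infty$ be separable and invariant with $\Theta(\mathcal A)\subset q(\mathcal D)$. Put $I=D\cap J$ and $\mathcal S=\mathcal D\cap\mathcal E$. For a representation $\sigma$ over $I$, define
$$\mathcal S_\sigma=\big\{(\dot y,\ y\oplus\sigma(\dot y)+k):\ y\in\mathcal S,\ k\in\mathcal I\otimes\mathcal K(\mathbb C\oplus\ell^2)\big\}.$$
Here $y$ acts as a multiplier of $\mathcal I$, and $k$ has the same degree as $y$. This bundle is an extension of $\mathcal A$ by $\mathcal I\otimes\mathcal K$.

**Lemma 3.5.** *There is a morphism $\Lambda:\mathcal S_\sigma\to\mathcal E$ that maps $\mathcal I\otimes\mathcal K$ into $\mathcal J$ and satisfies $\Lambda(\dot y,y\oplus\sigma(\dot y))=y$ for $y\in\mathcal S$.*

*Proof.* We first find a bounded sequence $t_1,t_2,\ldots\in J$ with
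$$a\,t_k^*yt_l\,b=a\,\sigma(\dot y)_{kl}\,b\qquad(a,b\in\mathcal I,\ y\in\mathcal S\cup\{1\}).\tag{5}$$
For a finite part of this system, apply Lemma 3.2 with $\xi$ far out in an approximate unit. We may take the $c_i$ to be finite matrices. Lift $d_i$ to $\tilde d_i\in\mathcal S$. Let $R=(r_1,r_2,\dots)$ come from Lemma 3.4, with $f$ almost a unit for the entries of the $c_i$. The row $\sum_i\tilde d_iRc_i$ is then an approximate solution. Saturation gives (5).

Put $t_0=1$ and $\Lambda(b\otimes e_{kl})=t_kbt_l^*$ for $k,l\ge0$. Taking $y\in I$ in (5) gives $\mathcal It_l\mathcal I=0$ for $l\ge1$. Together with the case $y=1$, this shows that $\Lambda$ is a morphism $\mathcal I\otimes\mathcal K\to\mathcal J$.

Expanding the square of the difference and using (5) gives $yt_lb=\sum_{k\ge1}t_k\sigma(\dot y)_{kl}b$ for $l\ge1$. Hence $y\Lambda(k)=\Lambda((y\oplus\sigma(\dot y))k)$. So
$$(\dot y,\ y\oplus\sigma(\dot y)+k)\longmapsto y+\Lambda(k)$$
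preserves products and adjoints. It is well defined because $\Lambda$ is the identity on $\mathcal I\otimes e_{00}$. ∎

A *lift* of $\Theta$ is a morphism $\Phi:\mathcal A\to\mathcal B_\infty$ with $q\Phi=\Theta$.

**Theorem 3.6.**

- (a) *If $[\Theta]\in KK^G(A,N_B)$ lies in the image of $KK^G(A,B_\infty)$, then $\Theta$ has a lift.*
- (b) *For every lift $\Psi$ and every $z\in KK^G(A,J)$ there is a lift $\Phi$ with $[\Phi,\Psi]=z$.*
- (c) *Lifts $\Phi,\Psi$ with $[\Phi,\Psi]=0$ are unitarily equivalent.*

*Proof.* In each part choose $D$ large enough to contain the given data and to witness the given KK-equalities.

(a) Write $[\Theta]=q_*[\pi_1,\pi_0]$ for a pair over $D$. Put $\pi'=0\oplus\pi_1\oplus\sigma_0$ and $\sigma=\pi_0\oplus\sigma_0$. The pair $(0\oplus q\pi_1,\Theta\oplus q\pi_0)$ over $q(D)$ has class zero. By Lemma 3.3, $q\pi'$ is approximately conjugate to $\Theta\oplus q\sigma$ by unitaries connected to $1$. Lift these to unitaries $W_n\in1+D\otimes\mathcal K$.

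For $y\in\mathcal S$, the element $W_n\pi'(\dot y)W_n^*-y\oplus\sigma(\dot y)$ lies in $\mathcal D\otimes\mathcal K$, and its distance from $\mathcal I\otimes\mathcal K$ tends to zero. Restrict all multipliers to $I\otimes\mathcal K$. We can then choose $s_n(a)\in\mathcal S_\sigma$ over $a\in\mathcal A$ with $s_n(a)-(a,W_n\pi'(a)W_n^*)\to0$. The maps $\Lambda s_n$ lift $\Theta$ and are asymptotically morphisms. Saturation gives a lift.

(b) Write $z=[\sigma',\sigma]$ for a pair over $I$, and put $\Phi(a)=\Lambda(a,\Psi(a)\oplus\sigma'(a))$. We have $\Psi(a)=\Lambda(a,\Psi(a)\oplus\sigma(a))$, and $\Lambda$ is the inclusion on the corner $\mathcal I$. By naturality, $[\Phi,\Psi]=z$.

(c) Regard $\Phi\oplus0$ and $\Psi\oplus0$ as a pair over $I$, and put $\sigma=0\oplus\sigma_0$. By Lemma 3.3, unitaries $1+k_n$ approximately conjugate $\Phi\oplus\sigma$ to $\Psi\oplus\sigma$. The unitaries $1+\Lambda(k_n)$ therefore approximately conjugate $\Phi$ to $\Psi$. Apply saturation. ∎

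## 4. Proof of Theorem A

Necessity is clear. For sufficiency, assume first that $A$ and $B$ are non-unital. Use $\Theta$ to identify $\bar{\mathcal A}$ and $\bar{\mathcal B}$ with a single bundle $\mathcal M$, and put
$$\mathcal P=\{f\in C([0,1],\mathcal M):f(0)\in\mathcal A,\ f(1)\in\mathcal B\}.$$
The boundary map of $0\to S\mathcal M\to\mathcal P\to\mathcal A\oplus\mathcal B\to0$ is the difference of the two inclusions into $\mathcal M$. So (1) gives a class
$$x\in\mathsf K_A(\mathcal P)\quad\text{with endpoints }(1,\kappa).$$
Fix $x$ for the rest of the proof.

**Step 1: a difference class.** Let $q:\mathcal D\to\mathcal N$ be a surjection with kernel $\mathcal J$, and let $j:\mathcal M\to\mathcal N$ be a morphism. Put
$$\mathcal V=\{(d_0,f,d_1)\in\mathcal D\oplus C([0,1],\mathcal N)\oplus\mathcal D:\ qd_0=f(0),\ qd_1=f(1)\}.$$
Let $\mathcal V_0$ be the sub-bundle where $f$ is constant. Both contain the ideal $\mathcal J\oplus\mathcal J$, with quotients $C([0,1],\mathcal N)$ and $\mathcal N$ respectively. By Lemma 2.2 and the five lemma, $\mathsf K_A(\mathcal V_0)\cong\mathsf K_A(\mathcal V)$. The two projections $\mathcal V_0\to\mathcal D$ agree modulo $\mathcal J$, so their difference defines $\partial:\mathsf K_A(\mathcal V)\to\mathsf K_A(\mathcal J)$.

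Suppose $\Phi:\mathcal A\to\mathcal D$ and $\Psi:\mathcal B\to\mathcal D$ lift the restrictions of $j$. They define a morphism $\mathcal P\to\mathcal V$ by $f\mapsto(\Phi f(0),jf,\Psi f(1))$. Push $x$ forward along it and apply $\partial$. Call the result
$$d(\Phi,\Psi)\in\mathsf K_A(\mathcal J).$$
This class is natural for maps of surjections compatible with $j$. Its image in $\mathsf K_A(\mathcal D)$ is $[\Phi]-\Psi_*\kappa$.

Changing the lifts changes the morphism $\mathcal P\to\mathcal V$ only in $\mathcal J\oplus\mathcal J$, where $\partial$ is the difference of the coordinates. Therefore
$$d(\Phi',\Psi')-d(\Phi,\Psi)=[\Phi',\Phi]-(\Psi',\Psi)_*\kappa.\tag{6}$$

The same construction with $\kappa^{-1}\otimes x\in\mathsf K_B(\mathcal P)$ gives $\kappa^{-1}\otimes d(\Phi,\Psi)$. So the condition $d(\Phi,\Psi)=0$ is symmetric in $A$ and $B$.

**Step 2: morphisms in both directions.** Use the surjection $\mathcal B_\infty\to\mathcal N_B$. By (1) and Theorem 3.6(a), the inclusion $\mathcal A\subset\mathcal M$ has a lift. By Theorem 3.6(b) and (6), we can choose a lift $\Phi$ with $d(\Phi,\iota_B)=0$.

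Reindexing fixes $\mathcal M$ and $\iota_B$. By naturality,
$$d(r^*\Phi,\iota_B)=r^*d(\Phi,\iota_B)=0.$$
Thus $[r^*\Phi,\Phi]=0$ by (6). Theorem 3.6(c) and Lemma 2.1 give
$$\Phi=\operatorname{Ad}U\circ\iota_B\varphi$$
for a unitary $U$ and a morphism $\varphi:\mathcal A\to\mathcal B$. Symmetrically, there is a lift $\Psi=\operatorname{Ad}V\circ\iota_A\psi$ of $\mathcal B\subset\mathcal N_A$ with $d(\iota_A,\Psi)=0$.

**Step 3: the morphisms are approximately inverse.** Let $\psi_\infty$ be $\psi$ applied coordinatewise, and put $\Gamma=\operatorname{Ad}V\circ\psi_\infty:\mathcal B_\infty\to\mathcal A_\infty$. It induces a morphism $\mathcal N_B\to\mathcal N_A$ that is tracially continuous on bounded sets. Since $\Gamma\iota_B=\Psi$, the induced morphism is the identity on $\mathcal B$, and hence on $\mathcal M$. Naturality gives
$$d(\Gamma\Phi,\Psi)=\Gamma_*d(\Phi,\iota_B)=0=d(\iota_A,\Psi).$$
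By (6) and Theorem 3.6(c), $\Gamma\Phi$ is unitarily equivalent to $\iota_A$. It is also a unitary conjugate of $\iota_A\psi\varphi$. So $\psi\varphi$ is approximately inner, and by symmetry so is $\varphi\psi$.

Elliott's intertwining argument gives an isomorphism $\mathcal A\to\mathcal B$ approximately unitarily equivalent to $\varphi$. It induces $\kappa_*$ on $K_0$, because $[\Phi]=(\iota_B)_*\kappa$ and $K_0(B)\to K_0(B_\infty)$ is injective.

**The unital case.** The tracially continuous tracial states of $\bar A$ are exactly the extensions of those of $A$. Hence $\Theta$ and all its matrix amplifications preserve $\|\cdot\|_2$. By the second formula for $\|\cdot\|_T$, the map $\Theta\otimes\mathrm{id}$ extends to a tracial conjugacy of $A\otimes\mathcal K$ and $B\otimes\mathcal K$, and (1) still holds.

The non-unital case gives an isomorphism $\mathcal A\otimes\mathcal K\to\mathcal B\otimes\mathcal K$ taking $[1_A]$ to $[1_B]$. Since $B$ has stable rank one [Rø], a unitary conjugate of it takes $1_A\otimes e_{11}$ to $1_B\otimes e_{11}$. Restrict to these corners. ∎

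## 5. Classification of tracial completions by twisted traces

In Sections 5 and 6, $A$ and $B$ are unital and admissible, and the actions are amenable and equivariantly $\mathcal Z$-stable. Outerness is not needed. We will use the relations
$$z_{g^{-1}}=z_g,\qquad z_gz_h=z_gz_{gh},\qquad\beta_k(z_g)=z_{kgk^{-1}}.$$
Under $z_g$, the automorphism $\beta_g$ fixes the centre pointwise.

Put $\|y\|_\tau=\tau(yy^*)^{1/2}$. The element of least $\|\cdot\|_\tau$-norm in the closed convex hull of $\{uyu^*:u\in U(B)\}$ commutes with $B$, so it equals $E(y)$ on the support of $\tau$. Consequently $\tau\mapsto\|E(y)\|_\tau^2$ is affine and upper semicontinuous on $T(B)$, and
$$\|E(y)\|=\sup_\tau\|E(y)\|_\tau\le\|y\|_2.$$
In particular $E$ extends to $\bar{\mathcal B}$.

### From single traces to all traces

The next lemma is a version of the local-to-global principles of [CETWW, SW]. A *test* is a finite sum $f(x,\tau)$ of terms $\|P(x)\|_\tau^2$ and $\|E(P(x))\|_\tau^2$. Here $x$ is a tuple in $\mathcal B$ with prescribed degrees and norm bounds, and each $P$ is a homogeneous *-polynomial with coefficients in $\mathcal B$. We also allow self-adjoint variables $h$ and their exponentials $e^{ih}$.

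**Lemma 5.1.** *If for each $\tau\in T(B)$ some $x$ has $f(x,\tau)<\varepsilon$, then some $x$ has $f(x,\tau)<\varepsilon$ for all $\tau$.*

*Proof.* The functions $f(x,\cdot)$ are affine and upper semicontinuous. By the minimax theorem there are $x_1,\dots,x_d$ with $\max_\tau\frac1d\sum_if(x_i,\tau)<\varepsilon$.

Equivariant $\mathcal Z$-stability gives matrix units $e_{ij}$ of a unital copy of $M_d$ in $N_B$ that commutes with all of $\mathcal B$. Put $x=\sum_ie_{ii}x_i$. Then $P(x)=\sum_ie_{ii}P(x_i)$. Traces and $E$ vanish on commutators with elements of degree $e$. Hence, asymptotically and uniformly, they take the same values on $e_{ii}y$ as on $y/d$, for $y\in\mathcal B$. By convexity of the squared norm, a late coordinate of $x$ is as required. ∎

Fix positive weights $(c_g)_{g\in G}$ with sum one. Given $\tau_n\in T(B)$, put $\tau_n'=\sum_gc_g\,\tau_n\beta_g$ and $L_n=\pi_{\tau_n'}(B)''$. By Connes' theorem [C2], $L_n$ is the tensor product of its centre with the hyperfinite II$_1$ factor $\mathcal R$.

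Call a tracial ultraproduct $(L,\tau)$ of the $(L_n,\tau_n')$ a *local model*. It inherits $\beta$, $z_g$, $w_g$ and $E$ coordinatewise, and $E|_L$ is its centre-valued trace. There is a natural morphism $\mathcal N_B\to\mathcal L$, which is surjective by Kaplansky's density theorem.

### A Rokhlin lemma modulo the inner part

**Lemma 5.2.** *Let $L$ be a local model, $S\subset L$ separable, $K\subset G$ finite and $\varepsilon>0$. There is a partition of unity by projections $(p_k)_{k\in F}$ in $L$, with $F\subset G$ finite, whose translates commute with each other and with $S$, such that*
$$q_g:=\sum_{k,l\in F}p_k\,\beta_g(p_l)\,z_{glk^{-1}}\quad\text{satisfies}\quad\tau(q_g)\ge1-\varepsilon\qquad(g\in K).$$

*Proof. Step 1: a symmetry.* We find a self-adjoint unitary $s\in L\cap S'$ with
$$E(s)=0,\qquad E(s\beta_g(s))=z_g\quad(g\in G).\tag{7}$$
Work in one $L_n$, with finitely many $g$ and a tolerance $\delta$. Let $Q\subset L_n$ be a unital matrix algebra. By Connes [C1, Theorem 1.2.1], if an automorphism $\theta$ is properly outer, then every nonzero projection dominates a nonzero $p$ with $\|p\theta(p)\|$ arbitrarily small.

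Write $\beta_g=\operatorname{Ad}c\circ\theta$, where $\theta$ fixes $Q$ pointwise. Expand $c$ as a finite sum of products of elements of $Q$ with unitaries $c'\in Q'\cap L_n$. Apply Connes' theorem successively to the automorphisms $\operatorname{Ad}c'\circ\theta$ of $(Q'\cap L_n)(1-z_g)$. By maximality, we obtain a countable partition of unity $(f_i)$ in $Q'\cap L_n$ with
$$\|f_i\beta_g(f_i)(1-z_g)\|\le\delta,\qquad E(f_i)\le\delta.$$

Put $s=\sum_i\pm f_i$ with independent random signs. The mean of $E(s)^2$ is at most $\delta$. The central elements $a_{ij}=(1-z_g)E(f_i\beta_g(f_j))$ satisfy $0\le a_{ij}\le\delta$, $\sum a_{ij}\le1$ and $\sum a_{ii}\le\delta$. So the mean of $(1-z_g)E(s\beta_g(s))^2$ is at most $\delta^2+2\delta$. Some choice of signs makes all these quantities small in trace.

For large $Q$, the element $s$ almost commutes with any prescribed finite set. In particular $z_g\beta_g(s)\approx z_gs$, since $\beta_g$ is inner under $z_g$. Doing this in each coordinate gives (7).

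*Step 2: a Gaussian family.* Choose $s_1,s_2,\dots$ satisfying (7) successively. Before each choice, enlarge $S$ to a separable invariant algebra that contains the earlier $s_j$ and the unitaries needed for Dixmier averaging of its own elements. The orbits of different $s_j$ then commute, and $E$ is multiplicative across them.

Put $W_n=\exp(in^{-1/2}\sum_{j\le n}s_j)$. By (7), $E(\beta_g(s_j)\beta_h(s_j))=z_{hg^{-1}}$. For $g_1,\dots,g_m\in G$ and integers $t_1,\dots,t_m$, Taylor expansion gives
$$E\Big(\prod_a\beta_{g_a}(W_n)^{t_a}\Big)=\prod_{j\le n}\Big(1-\frac{\nu}{2n}+O(n^{-3/2})\Big)\to e^{-\nu/2},\qquad\nu=\sum_{a,b}t_at_b\,z_{g_bg_a^{-1}}.$$
A diagonal argument gives a unitary $W$ with exactly these limiting moments, whose translates commute with the original $S$. Commutators of translates have trace one, so the translates commute with each other.

Condition on the centre. The relation "$z_{hg^{-1}}=1$" partitions $G$ into classes. The moments show that the variables $\beta_g(W)$ coincide within each class and are independent between classes, with the wrapped Gaussian law. This law has no atoms. Applying a Borel function gives variables $Y_C$, indexed by the classes $C$, that are independent and exponential with mean one.

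*Step 3: selection by exponential clocks.* Apply (2) for $\beta$ with $y=v_g$, and normalize the function $h\mapsto\operatorname{tr}(\zeta(h)^*\zeta(h))$. By Cauchy–Schwarz we get a function $m$ from $G$ to the positive part of the centre, with finite support $F$, such that
$$\sum_km(k)=1,\qquad\sum_k|\beta_g(m(g^{-1}k))-m(k)|\le\varepsilon\quad(g\in K).\tag{8}$$
Write $m(C)=\sum_{k\in C}m(k)$. Select the class $C$ minimizing $Y_C/m(C)$. Fix an ordering of $F$, and let $p_k$ be the event that $k$ is the first element of $F\cap C$.

On $\beta_g(p_l)$, the element $gl$ lies in the class selected using the weights $m'(k)=\beta_g(m(g^{-1}k))$. So $q_g$ is the event that $m$ and $m'$ select the same class.

Let $m^-(C)$ and $m^+(C)$ be the smaller and larger of $m(C)$ and $m'(C)$. Both weights select $C$ if $Y_C/m^-(C)<Y_{C'}/m^+(C')$ for all $C'\ne C$. This has probability at least $m^-(C)/\sum_{C'}m^+(C')$. Summing over $C$ and using (8) gives $\tau(q_g)\ge1-\varepsilon$. ∎

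### Uniqueness and existence

**Proposition 5.3.** *Let $\Theta,\Theta':\mathcal A\to\mathcal N_B$ be unital morphisms, represented by $(\Theta_n),(\Theta_n')$.*

- (a) *If $\|E\Theta_n(y)-E\Theta_n'(y)\|\to0$ for all $y$, then $\Theta$ and $\Theta'$ are conjugate by a sequence of unitaries of $B$.*
- (b) *A unitary of $N_B$ that commutes with $\Theta(\mathcal A)$ equals $e^{ih}$, where $h=h^*$ commutes with $\Theta(\mathcal A)$ and $\|h\|\le\pi$.*

*Proof.* It suffices to solve each problem approximately in every local model. Indeed, suppose a finite test fails in infinitely many coordinates. Lemma 5.1 gives traces $\tau_n$ at which it fails, and hence a local model in which it has no approximate solution. Here we use that all unitaries of $L$ are exponentials. Part (b) is now immediate, since $L\cap\Theta(\mathcal A)'$ is a von Neumann algebra.

For (a), we first match the inner parts. Let $Z_0$ be a separable central von Neumann subalgebra of $L$ containing all $z_h$, all $w_{hk}w_k^*w_h^*$, and the values of a sequence of increasingly invariant functions $m$ as in (8). The elements $c\,\Theta(y)w_h^*$, with $c\in Z_0$ and $y\in\mathcal A_h$, span a *-algebra. Let $Q$ be its weak closure.

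The algebra $Q$ is injective. To see this, disintegrate over $Z_0$. At almost every point $t$, the set $H_t=\{h:z_h(t)=1\}$ is a subgroup. By (8), the probability measures $m(\cdot)(t)$ on $G$ are almost $H_t$-invariant, so $H_t$ is amenable. The fibre of $Q$ is generated by a representation of a twisted crossed product of $A$ by $H_t$, which is nuclear.

Since $E\Theta=E\Theta'$, the rule $c\,\Theta(y)w_h^*\mapsto c\,\Theta'(y)w_h^*$ extends to an embedding $Q\to L$ that preserves the centre-valued trace. By hyperfiniteness [C2], comparison of projections and a diagonal argument, it is implemented by a unitary $x\in L$. Thus
$$z_h\,x\Theta(y)x^*=z_h\,\Theta'(y)\qquad(y\in\mathcal A_h).$$

Put $x_k=\Theta'(u_k)x\Theta(u_k)^*$. Each $x_k$ conjugates $\Theta|_A$ to $\Theta'|_A$, and $x_h=x_k$ under $z_{hk^{-1}}$. Choose $(p_k)$ from Lemma 5.2, commuting with $x$, the coefficients of $\Theta$ and $\Theta'$, and all their translates. The unitary $\bar x=\sum_kp_kx_k$ conjugates $\Theta|_A$ to $\Theta'|_A$. Moreover
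$$\Theta'(u_g)\,\bar x\,\Theta(u_g)^*=\sum_l\beta_g(p_l)x_{gl}$$
agrees with $\bar x$ under $q_g$. So $\bar x$ approximately conjugates $\Theta$ to $\Theta'$. ∎

**Proposition 5.4.** *For every isomorphism $\gamma:\mathsf T(\alpha)\to\mathsf T(\beta)$ there is a tracial conjugacy $\Theta$ with $E\Theta=\gamma E$.*

*Proof. One trace.* Fix $\tau\in T(B)$, form $\tau'$ as above, and let $L_B=\pi_{\tau'}(B)''$. This is an invariant summand of $\hat B$. Let $L_A$ be the summand of $\hat A$ corresponding to it under $\gamma$. Each is the tensor product of its centre with $\mathcal R$. Choose an isomorphism $\theta:L_A\to L_B$ equal to $\gamma$ on the centre.

For $y\in L_Au_h$, write $z_hy=aw_h$ with $a\in L_Az_h$, and define $\theta(y)=\theta(a)\gamma(w_h)$. This extension is linear and contractive on each fibre, and preserves adjoints. Since $z_hz_{h'}=z_hz_{hh'}$, it satisfies
$$\theta(y)\theta(y')=z_h\,\theta(yy')\qquad(y\in L_Au_h).\tag{9}$$

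Apply Lemma 5.2 in the ultrapower of $L_B$, with $S=L_B$. For $y\in\mathcal A_g$ put
$$\Xi(y)=\sum_{k,l}p_k\,v_k\,\theta(u_k^*yu_l)\,v_l^*\,p_l.$$
The summands are supported on the orthogonal projections $p_k\beta_g(p_l)$, which commute with $L_B$. So $\Xi$ is contractive. It is unital and preserves adjoints, and (9) gives
$$\Xi(y)\Xi(y')=q_g\,\Xi(yy').$$

Under $z_g$ we have $\beta_g(p_l)=p_l$. If $z_gy=aw_g$, equivariance of $\gamma$ therefore gives
$$z_g\Xi(y)=\sum_kp_k\,\beta_k\theta\alpha_k^{-1}(a)\,\gamma(w_g).$$
Dixmier averaging shows that $E(p_kb)=E(p_k)E(b)$ for $b\in L_B$. Hence $E\Xi(y)=\gamma E(y)$.

*All traces.* Since $\gamma$ preserves the distinguished subspaces, each $\gamma E(y)$ is a norm limit of elements $E(b)$ with $b\in\mathcal B$. So the conditions of being a unital morphism and satisfying $E\Theta=\gamma E$ can be expressed, to any accuracy on a finite set, by a test. By Kaplansky's theorem, the construction above solves that test at each trace. Lemma 5.1 now gives a unital morphism $(\Theta_n):\mathcal A\to\mathcal N_B$ with $E\Theta_n\to\gamma E$ pointwise in norm.

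By Proposition 5.3(a), this morphism is conjugate to all its reindexings. The tracial form of Lemma 2.1 gives $\Theta:\mathcal A\to\bar{\mathcal B}$ with $E\Theta=\gamma E$. Since $\|y\|_2^2=\|E(yy^*)\|$, it is tracially isometric and extends to $\bar{\mathcal A}$.

Construct $\Theta'$ from $\gamma^{-1}$ in the same way. Both composites preserve $E$, so they are approximately inner in $\|\cdot\|_2$ by Proposition 5.3(a). Elliott's intertwining argument in the complete separable unit balls of the fibres gives the required isomorphism. ∎

## 6. The KK-class of a map of twisted traces

Approximate unitary equivalence in $\|\cdot\|_2$ gives no control in norm, so the following statement needs a separate argument.

**Proposition 6.1.** *Unital morphisms $\Theta,\Theta':\mathcal A\to\bar{\mathcal B}$ with $E\Theta=E\Theta'$ have the same class in $KK^G(A,\bar B)$.*

*Proof.* Put $M=\bar B$. We use two facts. First, $M$ has real rank zero [ET]. Second, projections in $M$ are compared by the traces in $T(B)$ [CCEGSTW, Theorem 7.17].

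Let $I\subset\ell^\infty(M)$ be the norm closure of the set of sequences with $\|a_n\|_2=O(2^{-n})$. It is an ideal, invariant under $G$ and under the shift $s(a)_n=a_{n+1}$.

*A summation map.* Let $X$ be the set of sequences $(\eta_n)$ in $M$ for which the partial sums of $\sum\eta_n^*\eta_n$ are norm bounded and converge in $\|\cdot\|_2$. It is a Hilbert $G$-$M$-module, on which $\ell^\infty(M)$ acts diagonally.

We claim that $I$ acts by compact operators. Let $a\ge0$ satisfy $\|a_n\|_2=O(2^{-n})$, and let $\varepsilon>0$. Real rank zero gives projections $p_n$ in the hereditary subalgebra of $(a_n-\varepsilon)_+$ with $\|a_n-p_na_n\|\le2\varepsilon$. For all sufficiently large $n$, say $n\ge n_0$, and all $\tau\in T(B)$,
$$\tau(p_n)\le\varepsilon^{-2}\|a_n\|_2^2<2^{-n}.$$
Since $M$ contains $\mathcal R$ unitally, it has orthogonal projections of constant traces $2^{-n}$. Comparison gives partial isometries $\xi_n$ with $\xi_n\xi_n^*=p_n$ and orthogonal source projections. The vector $\xi=(\xi_n)_{n\ge n_0}$ lies in $X$, and the rank-one operator $\xi\langle\xi,\cdot\rangle$ is the diagonal operator $(p_n)_{n\ge n_0}$. The first $n_0-1$ coordinates also act compactly. This proves the claim.

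The first coordinate makes $M$ a full invariant corner of $\mathcal K(X)$. So $I\to\mathcal K(X)$ induces a map $\Sigma:KK^G(A,I)\to KK^G(A,M)$. The decomposition $X\cong M\oplus X$ gives
$$\Sigma=(\mathrm{ev}_1)_*+\Sigma\circ s_*.\tag{10}$$

*A shift-invariant class.* By Proposition 5.3(a) there are unitaries $x_n$ such that $\Theta_n=\operatorname{Ad}x_n\circ\Theta$ converges pointwise to $\Theta'$ in $\|\cdot\|_2$. Then $x_mx_n^*$ almost commutes with $\Theta'(\mathcal A)$ for large $m,n$. Fix a dense sequence $(y_j)$ in $\mathcal A$. By Proposition 5.3(b), after passing to a subsequence there are self-adjoint $h_n$ with $\|h_n\|\le\pi$ such that
$$\|\Theta_n(y_j)-\Theta'(y_j)\|_2,\qquad\|[h_n,\Theta'(y_j)]\|_2,\qquad\|x_{n+1}x_n^*-e^{ih_n}\|_2$$
are all less than $2^{-n}$ for $j\le n$.

The morphism $\Xi=(\Theta_n)_n$ agrees modulo $I$ with the constant morphism $\Theta'$. Put $z=[\Xi,\Theta']\in KK^G(A,I)$. With $h=(h_n)$, we have $s\Xi=\operatorname{Ad}(oe^{ih})\circ\Xi$ for a unitary $o\in1+I$. Conjugation by $o$ does not change the difference class. Since $h$ commutes with $\Theta'$ modulo $I$, the pairs $(\operatorname{Ad}e^{ith}\circ\Xi,\Theta')$, for $0\le t\le1$, form a homotopy. Hence $s_*z=z$.

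Now (10) gives $0=(\mathrm{ev}_1)_*z=[\Theta]-[\Theta']$. ∎

**Proof of Theorem B.** Part 1 is Propositions 5.4 and 6.1. For part 2, a cocycle conjugacy $\varphi$ induces an isomorphism $\gamma$ with $E\varphi=\gamma E$, and $\kappa=[\varphi]$ is as required. Conversely, given $(\kappa,\gamma)$, take $\Theta$ from part 1. Then (1) holds, and Theorem A applies. ∎

## 7. Proof of Corollary C

Necessity is clear. Conversely, a cocycle conjugacy of the weak closures restricts to a tracial conjugacy $\Theta$. It remains to find $\kappa$.

For torsion-free amenable $G$, a $KK^G$-morphism is invertible if it is invertible in KK ([HK]; [MN, Theorem 8.5]). Consequently a $G$-algebra $A$ satisfying the UCT lies in the localizing subcategory generated by $C_0(G)$: its cellular approximation is a K-theory isomorphism between UCT algebras, and so is invertible. Since $KK^G_*(C_0(G),\cdot)=K_*(\cdot)$, the functor $KK^G(A,\cdot)$ then inverts every equivariant homomorphism that is an isomorphism on K-theory.

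*The algebras $\mathcal W$ and $\mathcal W\otimes\mathcal K$.* They are KK-contractible, so both actions are $KK^G$-contractible. The class $\kappa=0$ is invertible and satisfies (1).

*The algebra $\mathcal Z$ and UHF algebras of infinite type.* The factor embeddings of $(A,\alpha)$ and $(A,\beta)$ into $(A\otimes A,\alpha\otimes\beta)$ are KK-equivalences, hence $KK^G$-equivalences. Let $\kappa$ be the first followed by the inverse of the second. It preserves the unit class.

Give $B'=A\otimes A\otimes\mathcal Z^{\otimes G}\otimes\mathcal Z$ the action $\alpha\otimes\beta\otimes\mathrm{shift}\otimes\mathrm{id}$. This action is outer on $\overline{B'}\cong\mathcal R$. So for $B'$, the map $E$ is the trace in degree $e$ and zero in all other degrees. Let $j:(\bar A,\beta)\to\overline{B'}$ be the second factor embedding.

The image under $j_*$ of the left side of (1) is the class of the first factor embedding. The image of the right side is $[j\Theta|_A]$. Since $A$ is monotracial, these two morphisms have the same composite with $E$. Their classes agree by Proposition 6.1, whose proof uses equivariant $\mathcal Z$-stability only for the codomain. A unital embedding of II$_1$ factors is an isomorphism on K-theory, so $j_*$ is injective. This proves (1).

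*The case $G=\mathbb Z$ with $A$ any UHF algebra.* Use the Pimsner–Voiculescu sequence
$$KK^1(A,C)\to KK^{\mathbb Z}(A,C)\to KK(A,C)\xrightarrow{\ \beta_*-\alpha^*\ }KK(A,C).$$
Every automorphism of $A$ has class $1$ in $KK(A,A)$. Taking $C=A$, we can therefore lift $1$ to an invertible $\kappa\in KK^{\mathbb Z}(A,A)$. For $C=\bar A\cong\mathcal R$, the UCT gives $KK^1(A,C)=0$ and $KK(A,C)=\operatorname{Hom}(K_0(A),\mathbb R)$. Both sides of (1) induce the trace on $K_0(A)$, so they agree.

In each case Theorem A finishes the proof. ∎
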